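\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Polyhedral singular sets]{Energy minimizing maps into analytic manifolds with polyhedral singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:}
Schoen and Uhlenbeck proved in 1982 that the singular set of an energy minimizing map has codimension at least three.
When the domain and the target are real analytic, it is natural to ask whether this set is an analytic variety, or whether it can have gaps.
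We show that it can have gaps: there is an explicit minimizing map from $\R^4$ to an analytic three-sphere whose singular set is a half-line.
More generally, every polyhedron of codimension at least three in $\R^m$ is the singular set of an energy minimizing map into a sphere with a real analytic metric.

\tableofcontents

\section{Introduction}

Let $(N,g)$ be a closed Riemannian manifold.
A map $u\in W^{1,2}_{loc}(\R^m,N)$ is called \emph{energy minimizing} if
\[
\int_B|du|_g^2\leq\int_B|dv|_g^2
\]
for every ball $B$ and every $v\in W^{1,2}(B,N)$ with the same trace as $u$.
Its \emph{singular set} $\sing u$ is the complement of the largest open set on which $u$ has a continuous representative.

The structure of this set is a basic problem of regularity theory.
By Schoen and Uhlenbeck \cite{SU82}, $u$ is smooth off $\sing u$, and $\sing u$ has Hausdorff dimension at most $m-3$.
Simon \cite{Si95} proved that it is countably $(m-3)$-rectifiable for real analytic targets, and Naber and Valtorta \cite{NV17} extended this to smooth targets.
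These results allow the singular set to have gaps. For instance, they allow a singular arc to stop at an interior point.

With data that are only smooth, singular sets in related problems can be very irregular.
Simon \cite{Si23} and Liu \cite{Liu} constructed, respectively, stable minimal hypersurfaces and area-minimizing submanifolds with fractal singular sets.
Jiang, Li and Yu \cite{JLY26} realized any compact null subset of an axis as the singular set of a stationary harmonic map.
All these constructions use metrics of class $C^\infty$, and they leave the analytic case open.

In the analytic category the known results point towards rigidity.
Hardt and Lin \cite{HL90} described the singular sets of minimizers from $B^4$ to the round $S^2$ in terms of isolated points and H\"older curves.
It was shown recently that, for minimizers into the round $S^2$, the top stratum of the singular set is a real analytic submanifold in every dimension \cite[Theorem B]{HRA26}.
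To our knowledge, in all previous examples with Euclidean domain and closed analytic target the singular set is a real analytic variety, and it was not known whether this must be so.
In this paper we answer the question in the negative.
The simplest example occurs in the lowest possible dimension and can be written down in full.

\begin{theo}\label{half}
Write points of $S^3$ as $(y,s)\in\R^3\times\R$, let $g_0$ be the round metric, and set
\[
g=(1+2s^2)\big((1+5s^2)\,g_0+5\,ds^2\big).
\]
Then the map $u:\R^3\times\R\to(S^3,g)$ given by
\[
u(x,z)=\frac{(x,\ \rho-z)}{|(x,\ \rho-z)|},\qquad \rho=\sqrt{|x|^2+z^2},
\]
is energy minimizing. Its singular set is the half-line $\{x=0,\ z\geq0\}$.
\end{theo}

An analytic function that vanishes on a half-line near its endpoint also vanishes on the continuation of the line.
So this singular set is not an analytic variety.

The same method realizes every piecewise linear set allowed by the dimension bound.
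By a \emph{convex polyhedron} we mean a nonempty intersection of finitely many closed half-spaces, bounded or not.
A \emph{polyhedron} is a nonempty finite union of convex polyhedra, which may have different dimensions.

\begin{main}
Let $K\subset\R^m$ be a polyhedron of dimension at most $m-3$.
There is an integer $q$ with the following property.
Every closed real analytic manifold $N$ of dimension at least $q$, for example $S^q$, carries a real analytic metric for which there is an energy minimizing map $u:\R^m\to N$ with
\[
\sing u=K.
\]
If $K$ is a cone with vertex $0$, then $u$ can be chosen homogeneous of degree zero.
\end{main}

Together with \cite{SU82}, this determines exactly which polyhedra are singular sets of minimizers into closed analytic manifolds.

Minimality will be proved by a calibration argument in the spirit of \cite{HaL82}.
We use the null Lagrangian with which Lin \cite{Li87} treated the map $x/|x|$.
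Fitting a functional to a given singular map by means of a null Lagrangian is an idea used by \v{S}ver\'ak and Yan \cite{SY00} for convex integrands, and White \cite{Wh92} designed smooth targets to produce non-unique tangent maps.
The difficulty here is to make the target closed and analytic, although the map is singular along one part of a linear subspace and regular along the rest.
The key step is a parameterization of the complement of an orthant, modulo dilations, by an open part of a sphere.
The parameterization has poles, but they cancel in all the quantities that enter the calibration.

In \S\ref{sec2} we introduce this parameterization.
In \S\ref{sec3} we use it to construct a map and a target metric for each convex polyhedron.
In \S\ref{sec4} we calibrate these maps, pass to unions and to arbitrary targets, and prove both theorems.

\section{Orthants, convex gauges and spheres}\label{sec2}

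Fix integers $n\geq3$ and $d\geq1$, and put $c=2d$.
The index $i$ runs from $1$ to $d$.
We write points of $\R^{n+d}$ as $w=(x,t)\in\R^n\times\R^d$ and consider the orthant
\[
O=\{(0,t):\ t_i\geq0\text{ for all }i\}.
\]
We also set
\[
S=\{(y,s)\in\R^n\times\R^d:\ |y|^2+|s|^2=1\},\qquad
S_+=\{(y,s)\in S:\ s_i>0\text{ for all }i\}.
\]

The function $\tau(r)=1/r-cr$ is a decreasing convex analytic diffeomorphism from $(0,\infty)$ onto $\R$.
Its inverse $\gamma$ is therefore positive, decreasing, convex and analytic, and $\gamma(0)^2=1/c$.
Define
\[
X:S_+\to\R^{n+d},\qquad X(y,s)=\big(y,\tau(s_1),\ldots,\tau(s_d)\big).
\]

\begin{lem}\label{polar}
Every $w=(x,t)\notin O$ can be written uniquely as
\begin{equation}\label{decomp}
w=\lambda(w)\,X(U(w)),\qquad \lambda(w)>0,\quad U(w)=(y,s)\in S_+.
\end{equation}
The maps $\lambda$ and $U$ are analytic on $\R^{n+d}\setminus O$, and $U$ is homogeneous of degree zero.
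Moreover $\lambda\geq|x|$, and $|y|^2\geq\frac12$ whenever all $t_i\geq0$.
\end{lem}

\begin{proof}
The function $G(x,t)=|x|^2+\sum_i\gamma(t_i)^2$ is convex and analytic, and $G(0)=d/c=\frac12$.
The map $X$ is a bijection from $S_+$ onto $\{G=1\}$, with inverse $(x,t)\mapsto(x,\gamma(t_1),\ldots,\gamma(t_d))$.

If $w\notin O$, then $x\neq0$ or some $t_i<0$, so $G(rw)\to\infty$ as $r\to\infty$.
By convexity there is exactly one $r>0$ with $G(rw)=1$, and $\frac{d}{dr}G(rw)>0$ there.
This gives \eqref{decomp} with $\lambda=1/r$.
Analyticity follows from the implicit function theorem, and homogeneity from uniqueness.

Finally, $|x|=\lambda|y|\leq\lambda$.
If all $t_i\geq0$, then $s_i=\gamma(t_i/\lambda)\leq\gamma(0)$, and hence $|s|^2\leq\frac12$.
\end{proof}

On the whole sphere $S$ put
\[
a_i=1+cs_i^2,\qquad D=1-2\sum_i\frac{s_i^2}{a_i}.
\]
Since $s_i^2/a_i<1/c$, the function $D$ is positive. Hence
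\begin{equation}\label{Phih}
\Phi=\frac1D\Big(y,\,-\frac{s_1^3}{a_1},\ldots,-\frac{s_d^3}{a_d}\Big),\qquad
h=\frac1D\Big(|dy|^2+\sum_i\Big(1+\frac2{a_i}\Big)ds_i^2\Big)
\end{equation}
define an analytic map $\Phi:S\to\R^{n+d}$ and an analytic Riemannian metric $h$ on all of $S$.

\begin{lem}\label{system}
For $w\notin O$, $v\in\R^{n+d}$ and $\xi\in T_{U(w)}S$, we have
\begin{equation}\label{sysU}
h\big(\xi,dU(v)\big)=\frac1{\lambda(w)}\big\langle d\Phi(\xi),v\big\rangle .
\end{equation}
\end{lem}

\begin{proof}
Set $\nu=D\Phi$, the product of the function $D$ and the map $\Phi$. We have
\[
\tau(s_i)=\frac{2-a_i}{s_i},\qquad \tau'(s_i)=-\frac{a_i}{s_i^2},\qquad
\frac{d}{ds_i}\Big(\frac{s_i^3}{a_i}\Big)=\frac{s_i^2(a_i+2)}{a_i^2}.
\]
Therefore, on $S_+$,
\begin{align*}
\langle\nu,X\rangle&=|y|^2-\sum_i\frac{s_i^2(2-a_i)}{a_i}=D,\\
\langle\nu,dX\rangle&=\langle y,dy\rangle+\sum_is_i\,ds_i=0,\\
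\langle d\nu(\xi),dX(\eta)\rangle&=\langle dy(\xi),dy(\eta)\rangle+\sum_i\frac{a_i+2}{a_i}\,ds_i(\xi)\,ds_i(\eta)=D\,h(\xi,\eta).
\end{align*}
The first two lines say that $\langle\Phi,X\rangle=1$ and $\langle\Phi,dX\rangle=0$, so $\langle d\Phi(\xi),X\rangle=0$.
The last two give $\langle d\Phi(\xi),dX(\eta)\rangle=h(\xi,\eta)$.
Differentiating \eqref{decomp} in the direction $v$, we get
\[
v=d\lambda(v)\,X+\lambda\,dX(dU(v)).
\]
Taking the inner product with $d\Phi(\xi)$ yields \eqref{sysU}.
\end{proof}

Geometrically, $\lambda$ is the gauge of the unbounded convex set $\{G\leq1\}$, and $\Phi\circ U$ is its gradient.
Up to a positive factor, $h|_{S_+}$ is the second fundamental form of $\{G=1\}$.
The function $\tau$ was chosen so that $\Phi$ and $h$ continue analytically across the walls $\{s_i=0\}$, with $h$ nondegenerate.

\section{On explicit construction of the maps and the target metrics}\label{sec3}

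\subsection{Convex polyhedra}\label{convex}
Let $K\subset\R^m$ be a convex polyhedron of dimension $k\leq m-3$, and let $n=m-k$.
After a rigid motion we have coordinates $(x,z)\in\R^n\times\R^k$ in which
\[
K=\{(0,z):\ \ell_1(z)\geq0,\ldots,\ell_d(z)\geq0\}
\]
for some affine functions $\ell_i$.
We allow the zero function, so we may assume $d\geq1$.
Let
\[
F:\R^m\to\R^{n+d},\qquad F(x,z)=(x,\ell_1(z),\ldots,\ell_d(z)),
\]
and let $L$ be the linear part of $F$.
Then $F^{-1}(O)=K$.
With the notation of \S\ref{sec2}, define
\[
u=U\circ F:\R^m\setminus K\to S,\qquad \Psi=L^{T}\Phi:S\to\R^m,
\]
and
\begin{equation}\label{metric}
g=(\tr_hb)\,h-b,\qquad\text{where}\quad b(\xi,\eta)=\langle d\Psi(\xi),d\Psi(\eta)\rangle .
\end{equation}

\begin{prop}\label{block}
\emph{(1)} The tensor $g$ is a real analytic Riemannian metric on $S$.

\emph{(2)} On $\R^m\setminus K$, with $\kappa=1/(\lambda\circ F)$, we have
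\begin{equation}\label{sysu}
h\big(\xi,du(v)\big)=\kappa\,\big\langle d\Psi(\xi),v\big\rangle
\qquad\text{for all }v\in\R^m,\ \xi\in T_uS.
\end{equation}

\emph{(3)} The map $u$ belongs to $W^{1,2}_{loc}(\R^m,S)$, and $\sing u=K$.
\end{prop}

\begin{proof}
(1) Analyticity is clear from \eqref{Phih}.
Let $b_\alpha\geq0$ be the eigenvalues of $b$ with respect to $h$.
The eigenvalues of $g$ are the sums $\sum_{\beta\neq\alpha}b_\beta$, so it suffices to show that $d\Psi$ has rank at least two everywhere.
The first $n$ components of $\Psi$ are $y/D$, and $D$ depends only on $s$.
For every $\eta\in\R^n$ with $\eta\perp y$, the vector $(\eta,0)$ is tangent to $S$ at $(y,s)$, and the first $n$ components of $d\Psi(\eta,0)$ are $\eta/D$.
Thus the rank is at least $n-1\geq2$.

(2) Apply Lemma \ref{system} to the vector $Lv$.

(3) By \eqref{sysu} and Lemma \ref{polar}, $|du|\leq C\kappa\leq C/|x|$.
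This is locally square integrable because $n\geq3$.
Since $u$ is bounded, and smooth off the subspace $\{x=0\}$ of codimension at least three, it lies in $W^{1,2}_{loc}$.

The map $u$ is analytic off $K$.
Now let $(0,z)\in K$, and let $e\in\R^n$ be a unit vector.
By Lemma \ref{polar}, for every $\varepsilon>0$ the $y$-component of $u(\pm\varepsilon e,z)$ is a positive multiple of $\pm e$, of length at least $1/\sqrt2$.
Since $u$ is continuous at the points $(\pm\varepsilon e,z)$, it has no continuous representative near $(0,z)$.
\end{proof}

\subsection{The half-line}\label{ray}
Take $m=4$, $n=3$, $d=1$ and $\ell_1(z)=2z$.
Then $c=2$, $a=1+2s^2$ and $D=1/a$.

Off the half-line, write $z=\rho\cos\theta$ and $|x|=\rho\sin\theta$ with $0<\theta\leq\pi$.
Put $s=\sin(\theta/2)$, $\lambda=2\rho s$ and $y=x/\lambda$.
Then $(y,s)\in S_+$ and $\lambda\tau(s)=2\rho(1-2s^2)=2z$, so $u(x,z)=(y,s)$.
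Since $(x,\rho-z)=\lambda\,(y,s)$, this is the map of Theorem \ref{half}.

Next, we have
\[
h=a\,g_0+2\,ds^2,\qquad \Psi=(ay,\,-2s^3).
\]
Write $(y,s)=(\omega\cos\phi,\ \sin\phi)$ with $\omega\in S^2$.
Then $\partial_\phi\Psi=3s\,(\omega\cos2\phi,\,-\sin2\phi)$, and so
\[
h=3\,d\phi^2+a\cos^2\phi\;|d\omega|^2,\qquad
b=9s^2\,d\phi^2+a^2\cos^2\phi\;|d\omega|^2 .
\]
Hence $\tr_hb=3s^2+2a$, and \eqref{metric} becomes
\[
g=6a\,d\phi^2+a(1+5s^2)\cos^2\phi\;|d\omega|^2=a\big((1+5s^2)g_0+5\,ds^2\big).
\]
This is the metric of Theorem \ref{half}.

\section{On the energy minimizing property}\label{sec4}

\subsection{Lin's null Lagrangian}
For an $m\times m$ matrix $M$ put
\[
\cL(M)=(\tr M)^2-\tr(M^2).
\]
For a linear map $P:\R^m\to T_pN$, let $|P|_g$ be its Hilbert--Schmidt norm.
We say that $u\in W^{1,2}_{loc}(\R^m,N)$ is \emph{calibrated} by smooth maps $\Psi_1,\ldots,\Psi_J:N\to\R^m$ if
\begin{equation}\label{cal}
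\sum_{j=1}^J\cL(d\Psi_j\circ P)\leq|P|_g^2
\qquad\text{for all }p\in N\text{ and all }P:\R^m\to T_pN,
\end{equation}
and equality holds almost everywhere for $P=du$.
The following is the argument of \cite{Li87}.

\begin{lem}\label{lin}
A calibrated map into a closed manifold is energy minimizing.
\end{lem}

\begin{proof}
Let $B$ be a ball, $f\in W^{1,2}(B,\R^m)$ and $\zeta\in C_c^\infty(B,\R^m)$.
Integration by parts gives
\[
\int_B\Big(\operatorname{div}f\,\operatorname{div}\zeta-\tr(df\,d\zeta)\Big)=0.
\]
By density this also holds for $\zeta\in W^{1,2}_0(B,\R^m)$.
Let $v\in W^{1,2}(B,N)$ have the same trace as $u$.
Taking $f=\Psi_j\circ v+\Psi_j\circ u$ and $\zeta=\Psi_j\circ v-\Psi_j\circ u$, we obtain
$\int_B\cL(d\Psi_j\circ dv)=\int_B\cL(d\Psi_j\circ du)$.
Therefore
\[
\int_B|du|_g^2=\sum_j\int_B\cL(d\Psi_j\circ du)=\sum_j\int_B\cL(d\Psi_j\circ dv)\leq\int_B|dv|_g^2 .\qedhere
\]
\end{proof}

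The next proposition explains the choice of the metric \eqref{metric}.

\begin{prop}\label{calib}
The map $u:\R^m\to(S,g)$ of \S\ref{convex} is calibrated by $\Psi$.
\end{prop}

\begin{proof}
Fix a point of $S$, and an $h$-orthonormal basis $\{e_\alpha\}$ of the tangent space that diagonalizes $b$.
The vectors $q_\alpha=d\Psi(e_\alpha)\in\R^m$ are then mutually orthogonal.
In this basis $g$ is diagonal, with $g(e_\alpha,e_\alpha)=\sum_{\beta\neq\alpha}|q_\beta|^2$.

Write $P(v)=\sum_\alpha\langle p_\alpha,v\rangle e_\alpha$ with $p_\alpha\in\R^m$. Then
\begin{equation}\label{norm}
|P|_g^2=\sum_{\alpha<\beta}\Big(|q_\beta|^2|p_\alpha|^2+|q_\alpha|^2|p_\beta|^2\Big).
\end{equation}
On the other hand $d\Psi\circ P=\sum_\alpha q_\alpha p_\alpha^T$, so
\begin{equation}\label{lag}
\begin{split}
\cL(d\Psi\circ P)
&=\sum_{\alpha,\beta}\Big(\langle q_\alpha,p_\alpha\rangle\langle q_\beta,p_\beta\rangle
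-\langle q_\alpha,p_\beta\rangle\langle q_\beta,p_\alpha\rangle\Big)\\
&=2\sum_{\alpha<\beta}\langle q_\alpha\wedge q_\beta,\ p_\alpha\wedge p_\beta\rangle .
\end{split}
\end{equation}
For each pair $\alpha<\beta$,
\[
2\langle q_\alpha\wedge q_\beta,\ p_\alpha\wedge p_\beta\rangle
\leq2|q_\alpha||q_\beta||p_\alpha||p_\beta|
\leq|q_\beta|^2|p_\alpha|^2+|q_\alpha|^2|p_\beta|^2 .
\]
This proves \eqref{cal} at every point of $S$.

For $P=du$, equation \eqref{sysu} says that $p_\alpha=\kappa q_\alpha$ for all $\alpha$.
Since the $q_\alpha$ are orthogonal, both \eqref{norm} and \eqref{lag} then equal $2\kappa^2\sum_{\alpha<\beta}|q_\alpha|^2|q_\beta|^2$.
\end{proof}

Theorem \ref{half} now follows from Propositions \ref{block} and \ref{calib}, Lemma \ref{lin} and the computation in \S\ref{ray}.

\subsection{Enlarging the target}
We use two classical facts from \cite{Ca57,Gr58}.
First, a closed real analytic manifold embeds analytically in a Euclidean space, and so it has an analytic metric.
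Second, Cartan's Theorems A and B hold on it: the global sections of a coherent analytic sheaf generate every stalk, and the first cohomology of such a sheaf vanishes.

\begin{lem}\label{enlarge}
Let $N_0$ be a compact analytic submanifold, without boundary, of a closed real analytic manifold $N$.
Let $g$ be an analytic metric on $N_0$, and let $u:\R^m\to(N_0,g)$ be calibrated by analytic maps $\Psi_1,\ldots,\Psi_J$.
Then $u:\R^m\to N$ is calibrated for some analytic metric on $N$.
\end{lem}

\begin{proof}
Fix an analytic metric $g_*$ on $N$.
The nearest point projection $\pi$ onto $N_0$ is an analytic submersion on a tubular neighborhood $V$.
On $V$ define
\[
\Psi_j^\sharp=\Psi_j\circ\pi,\qquad
g^\sharp(\xi,\xi)=g(d\pi\,\xi,d\pi\,\xi)+|\xi'|_{g_*}^2,
\]
where $\xi'$ is the $g_*$-orthogonal projection of $\xi$ onto $\ker d\pi$.
Then $g^\sharp$ is an analytic metric on $V$ that induces $g$ on $N_0$.
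Applying \eqref{cal} to $d\pi\circ P$ shows that $g^\sharp$ and the $\Psi_j^\sharp$ satisfy \eqref{cal} on $V$.

Let $\cI$ be the ideal sheaf of $N_0$. It is coherent because $N_0$ is a submanifold.
By Theorem A and compactness, finitely many global functions generate $\cI$.
The sum $\chi$ of their squares is analytic, vanishes exactly on $N_0$, and is bounded below by a positive multiple of $\dist(\cdot,N_0)^2$.

Let $\mathcal E$ be the sheaf of sections of an analytic vector bundle over $N$.
A section of $\mathcal E$ over $V$ defines a global section of $\mathcal E/\cI^3\mathcal E$.
By Theorem B applied to $\cI^3\mathcal E$, the latter lifts to a global section of $\mathcal E$.
We thus obtain analytic maps $\widetilde\Psi_j:N\to\R^m$ and an analytic symmetric $2$-tensor $\widetilde g$ on $N$ such that, near $N_0$,
\[
d\widetilde\Psi_j-d\Psi_j^\sharp=O(\chi),\qquad \widetilde g-g^\sharp=O(\chi).
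\]

It follows that on a smaller neighborhood of $N_0$ the tensor $\widetilde g$ is positive definite and
\begin{equation}\label{almost}
\sum_j\cL(d\widetilde\Psi_j\circ P)\leq\tr(P^*\widetilde g)+C\chi\,|P|_{g_*}^2
\end{equation}
for some constant $C$. Here $P^*\widetilde g$ is the pull-back of $\widetilde g$ to $\R^m$.
Outside that neighborhood $\chi$ has a positive lower bound.
After increasing $C$, inequality \eqref{almost} therefore holds on all of $N$, and
\[
g'=\widetilde g+C\chi\,g_*
\]
is positive definite everywhere.
Thus $g'$ is an analytic metric, and \eqref{almost} is \eqref{cal} for $g'$ and the $\widetilde\Psi_j$.
On $TN_0$ we have $g'=g$ and $d\widetilde\Psi_j=d\Psi_j$, so equality still holds for $P=du$.
\end{proof}

\subsection{Proof of the main theorem}
Write $K=K_1\cup\cdots\cup K_J$, where the $K_j$ are convex polyhedra of dimension at most $m-3$.
By Propositions \ref{block} and \ref{calib}, for each $j$ we have a unit sphere $S_j\subset\R^{n_j+d_j}$, an analytic metric $g_j$ on it, and a map $u_j\in W^{1,2}_{loc}(\R^m,S_j)$.
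This map has singular set $K_j$ and is calibrated by an analytic map $\Psi_j$.
The rigid motions used in \S\ref{convex} do no harm, since $\cL$ is invariant under conjugation.

Give $N_0=S_1\times\cdots\times S_J$ the product metric $g$, and regard each $\Psi_j$ as a map on $N_0$.
Set $u=(u_1,\ldots,u_J)$.
For $P=(P_1,\ldots,P_J)$ we have
\[
\sum_j\cL(d\Psi_j\circ P_j)\leq\sum_j|P_j|_{g_j}^2=|P|_g^2,
\]
with equality for $P=du$. So $u$ is calibrated.
A map into a product is continuous exactly where all its components are, and hence
\[
\sing u=K_1\cup\cdots\cup K_J=K.
\]

Put $q=\sum_j(n_j+d_j)$, so that $N_0$ is a compact analytic submanifold of $\R^q$.
If $N$ is a closed analytic manifold of dimension at least $q$, then $N_0$ embeds analytically in a coordinate ball of $N$.
By Lemmas \ref{enlarge} and \ref{lin}, the map $u:\R^m\to N$ is energy minimizing for an analytic metric on $N$.

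Finally, suppose that $K$ is a cone with vertex $0$.
Near $0$ it agrees with the union of those $K_j$ that contain $0$.
So $K$ is the union of the tangent cones of these $K_j$ at $0$, and we may assume that every $K_j$ is a convex polyhedral cone.
In \S\ref{convex} we can then take the rigid motion and the functions $\ell_i$ to be linear.
By Lemma \ref{polar}, every $u_j$ is then homogeneous of degree zero, and so is $u$. \qed

\medskip
\emph{Remarks.}
(a) Suppose that $K$ is compact and lies in an open ball $B$.
Then the boundary map $u|_{\partial B}$ is analytic too, and $u$ is the only minimizer with these boundary values.
Indeed, another minimizer $v$, extended by $u$, minimizes energy in every larger ball.
By \cite{SU82} and \cite{Mo58}, both maps are analytic off a closed set of dimension at most $m-3$.
The complement of such a set is connected, and $u=v$ outside $B$, so $u=v$ almost everywhere.

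(b) Every compact semialgebraic subset of $\R^m$ is carried onto a polyhedron by a homeomorphism of $\R^m$ \cite{Hi75}.
So every such set of dimension at most $m-3$ occurs as a singular set, up to ambient homeomorphism.
By Sullivan's theorem \cite{Su71}, the link of any point in a real analytic variety has even Euler characteristic.
Thus a singular set need not even be homeomorphic to an analytic variety. A segment and a tripod in $\R^4$ are examples.

(c) In Theorem \ref{half}, the tangent map at each point $(0,z)$ with $z>0$ is $x/|x|$, with values in the totally geodesic round two-sphere $\{s=0\}$.
So the singularities along the open half-line have the same model as those in \cite{HL90,HRA26}.
Here, however, that two-sphere is contractible in the target.

(d) Our target metric depends on $K$, and we make no claim about round targets.
The construction also uses only finitely many convex pieces.
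It does not decide whether, for analytic data, a singular set can have infinitely many components near an interior point, or non-integer dimension.

\begin{thebibliography}{HRA26}

\bibitem[Ca57]{Ca57} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France \textbf{85} (1957), 77--99.

\bibitem[Gr58]{Gr58} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. Math. \textbf{68} (1958), 460--472.

\bibitem[HL90]{HL90} R. Hardt and F.-H. Lin, \emph{The singular set of an energy minimizing map from $B^4$ to $S^2$}, Manuscripta Math. \textbf{69} (1990), 275--289.

\bibitem[HaL82]{HaL82} F.R. Harvey and H.B. Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem[HRA26]{HRA26} \emph{Higher regularity and analyticity of $C^{1,\alpha}$ singular strata}, preprint, arXiv:2612.20558.

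\bibitem[Hi75]{Hi75} H. Hironaka, \emph{Triangulations of algebraic sets}, Proc. Sympos. Pure Math. \textbf{29} (1975), 165--185.

\bibitem[JLY26]{JLY26} W. Jiang, C. Li and W. Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.

\bibitem[Li87]{Li87} F.-H. Lin, \emph{A remark on the map $x/|x|$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{305} (1987), 529--531.

\bibitem[Liu]{Liu} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities}, to appear in Ann. Math.

\bibitem[Mo58]{Mo58} C.B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem[NV17]{NV17} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. Math. \textbf{185} (2017), 131--227.

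\bibitem[SU82]{SU82} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Diff. Geom. \textbf{17} (1982), 307--335.

\bibitem[Si95]{Si95} L. Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. PDE \textbf{3} (1995), 1--65.

\bibitem[Si23]{Si23} L. Simon, \emph{Stable minimal hypersurfaces in $\mathbb R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\mathbb R^\ell$}, Ann. Math. \textbf{197} (2023), 1205--1234.

\bibitem[Su71]{Su71} D. Sullivan, \emph{Combinatorial invariants of analytic spaces}, Lecture Notes in Math., Vol. 192, Springer, 1971, 165--168.

\bibitem[SY00]{SY00} V. \v{S}ver\'ak and X. Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. PDE \textbf{10} (2000), 213--221.

\bibitem[Wh92]{Wh92} B. White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. \textbf{26} (1992), 125--129.

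\end{thebibliography}
\end{document}
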